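# Local laws for arbitrary polynomials in non-Hermitian random matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a local law for the eigenvalues of an arbitrary non-commutative polynomial in non-Hermitian random matrices. The entries are assumed to have four finite moments and a density bounded by a power of $n$. With probability at least $1-n^{-Q}$, the linear statistic of a test function $f$ differs from its value under the Brown measure by $O(\log^3 n)\|\Delta f\|_{L^1}$. This holds at every point of the plane and on every polynomial scale. No regularity of the Brown measure and no stability of the self-consistent equation is assumed. Products of elliptic matrices and the weakly non-Hermitian regime are special cases. For every self-adjoint polynomial in Wigner matrices we also prove, with no density assumption, that the Kolmogorov distance to the limiting distribution is $O(n^{-1}\log^2 n)$.

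## 1. Introduction

Let $X^{(1)},\dots,X^{(m)}$ be $n\times n$ random matrices with centred entries of variance $1/n$, and let $P$ be a polynomial in $m$ non-commuting variables. We study the eigenvalues $\lambda_1,\dots,\lambda_n$ of
$$\mathbf X=P(X^{(1)},\dots,X^{(m)}).$$
For a Borel set $B\subset\mathbb C$ put $N_B=\#\{j:\lambda_j\in B\}$ and $\mu_n(B)=N_B/n$. The best understood case is the product.

**Theorem 1.1** (Macroscopic regime; [TV10] for $m=1$, [GT10, OS11] for $m\ge2$). *Let $P=x_1\cdots x_m$, and let the entries of all $\sqrt nX^{(q)}$ be independent copies of a centred variable with variance one and a finite moment of order $2+\delta$. Then $\mu_n$ converges weakly in probability to the measure $\mu^{(m)}$ with density $(\pi m)^{-1}|z|^{2/m-2}\mathbb 1[|z|\le1]$.*

A *local law* with limit $\mu$ is an estimate
$$\Big|\sum_{j=1}^nf(\lambda_j)-n\int f\,d\mu\Big|\le q(n)\,\|\Delta f\|_{L^1}\tag{1.1}$$
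with slowly growing $q(n)$. The right side does not change when $f$ is dilated. Hence (1.1) describes the spectrum in every disc that is expected to contain many more than $q(n)$ eigenvalues.

For $m=1$, such estimates with $q(n)=n^\varepsilon$ were proved by Bourgade, Yau and Yin [BYY14], Tao and Vu [TV15] and Yin [Y14]. Variance profiles and the elliptic ensemble were treated in [AEK18] and [AK22]. Nemish [N17] proved the bulk local law for products. Götze, Naumov and Tikhomirov [GNT17] obtained it with $q(n)=O(\log^5n)$ under $4+\delta$ moments. They asked about the case $\delta=0$, about products of elliptic matrices, and about weak non-Hermiticity.

For a general polynomial, the expected limit is the Brown measure of the corresponding polynomial in free operators. Śniady [S02] proved convergence after a vanishing Gaussian perturbation of $\mathbf X$. Cook, Guionnet and Husson [CGH22] proved it without perturbation for quadratic polynomials in Ginibre matrices. We also recall an announcement by Y. Han of the macroscopic law in higher degree for Ginibre matrices. We could not consult it, and we claim no priority for macroscopic statements.

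A local law for general $P$ meets two obstacles. The first is the stability of the self-consistent equation, which is a matrix equation depending on $P$. This is a difficulty even for self-adjoint polynomials. Anderson [A15] treated the anticommutator. Erdős, Krüger and Nemish [EKN20] proved a bulk law under boundedness and stability hypotheses, to be checked for each polynomial. The edges of quadratic polynomials were studied in [FKN24]; see also the recent preprint [B26] on bulk universality. The second obstacle is the control of the smallest singular values of $\mathbf X-z$.

In this paper we prove (1.1) for every $P$, in the whole plane, with $q(n)=O(\log^3n)$. The proof has three ingredients.

1. We reveal the matrices one row and column at a time, while the matrix-valued spectral parameter $b$ moves along a characteristic. In a trace norm weighted by $\operatorname{Im}b$, the linearized evolution of the error is a contraction up to a negligible factor. This replaces the stability analysis.
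2. We do not take $\operatorname{Im}b$ to be a scalar. A variational problem selects it so that about $\log^2n$ eigenvalues are resolved in every direction.
3. We bound the determinant from below by using the last few rows and columns to simulate arbitrary perturbations of small rank. Burnside's theorem makes this possible.

Several ideas have predecessors. The passage from a Kolmogorov distance to the logarithmic potential follows [GNT17], and linearization is taken from [HT05]. Characteristics have been used for Gaussian flows, for example in [HL19, SW19]. The variational problem resembles operator scaling [GGOW20]. Burnside's theorem was applied to determinants of pencils in [KV17], and small singular values were removed by adding rows and columns in [SSS23].

### 1.1. Notations

1. $\operatorname{tr}$ is the trace on $d\times d$ matrices and $\operatorname{Tr}$ the trace on larger ones. Neither is normalized. The operator, Hilbert–Schmidt and trace norms are $\|\cdot\|$, $\|\cdot\|_2$ and $\|\cdot\|_1$.
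2. We identify $a\in M_d(\mathbb C)$ with $a\otimes I$. For $B\in M_d(\mathbb C)\otimes M_j(\mathbb C)$, $\langle B\rangle\in M_d(\mathbb C)$ is the sum of its $j$ diagonal blocks.
3. $s=(s_1,\dots,s_D)$ is a free family of standard semicircular operators, with trace $\tau$. For Brown measures and Fuglede–Kadison determinants we refer to [MS17].
4. For an $N\times N$ matrix $B$, $\mathcal D_k(B)=\|\wedge^{N-k}B\|$ is the product of all but the $k$ smallest singular values. It is submultiplicative, and equals $|\det B|\,\|\wedge^kB^{-1}\|$ for invertible $B$.
5. Constants $C,c>0$ do not depend on $n$, which is assumed large. A statement holds *with high probability* (w.h.p.) if, for every $Q$, its constants can be chosen so that it has probability at least $1-n^{-Q}$.

## 2. Main results

It is convenient to express all matrices through Hermitian ones.

**Definition 2.1** (Conditions **(C0)**). The matrices $W_1,\dots,W_D$ are Hermitian, and the vectors $w_{jk}=\sqrt n\,\big((W_\alpha)_{jk}\big)_{\alpha\le D}\in\mathbb C^D$ satisfy:

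- $w_{jk}$, $1\le j\le k\le n$, are independent and centred;
- $\mathbb E\,w_{jk}w_{jk}^*=I_D$ for $j<k$;
- $\mathbb E|w_{jk}|^4\le\mu_4$ for all $j\le k$.

The coordinates of $w_{jk}$ may be dependent, and the laws may depend on $j,k,n$. By Markov's inequality, w.h.p. $\|W_\alpha\|\le n^C$.

**Definition 2.2** (Conditions **(C1)**). Conditions **(C0)** hold, and there is a constant $\kappa$ such that:

- $X^{(q)}=\sum_\alpha T_{q\alpha}W_\alpha$, where the deterministic $m\times D$ matrix $T$ may depend on $n$ and $n^{-\kappa}I\le TT^*\le\kappa I$;
- for $j<k$, the vector $(X^{(q)}_{jk},X^{(q)}_{kj})_{q\le m}$ lies in a fixed real subspace of $\mathbb C^{2m}$ whose complex span is $\mathbb C^{2m}$, and has a density bounded by $n^\kappa$ on that subspace;
- the same holds for $(X^{(q)}_{jj})_{q\le m}$, with a fixed real subspace of $\mathbb C^m$.

For example, independent real or complex matrices with i.i.d. entries of bounded density and finite fourth moment satisfy **(C1)**. One takes $(X+X^*)/\sqrt2$ and $(X-X^*)/(i\sqrt2)$ as the Hermitian matrices. In the complex case both $X$ and $X^*$ may be used as variables. Complex Hermitian Wigner matrices with such entries are also allowed.

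Let $p=P(Ts)$, and let $\mu_P$ be its Brown measure. It is the probability measure determined by
$$\mathcal U(z):=\tau(\log|p-z|)=\int\log|z-w|\,d\mu_P(w).$$

**Theorem 2.3** (Local regime). *Assume **(C1)**, and let $P$ be any non-constant polynomial. For all $Q,R>0$ there is $C$ such that, with probability at least $1-n^{-Q}$,*
$$\Big|\sum_{j=1}^nf(\lambda_j)-n\int f\,d\mu_P\Big|\le C\log^3n\,\|\Delta f\|_{L^1}+n^{-Q}\|\Delta f\|_{L^\infty}\tag{2.1}$$
*simultaneously for all $f\in C^2$ supported in $\{|z|\le R\}$. The constant depends only on $P,D,\mu_4,\kappa,Q,R$ and the two subspaces in **(C1)**.*

The Hermitian input to this theorem needs no density.

**Theorem 2.4** (Self-adjoint polynomials). *Assume **(C0)**. Let $S$ be a self-adjoint polynomial of degree $g\ge1$ in $D$ variables, possibly depending on $n$. Suppose its coefficients are at most $\kappa$ in modulus, and some word of length $g$ has a coefficient of modulus at least $n^{-\kappa}$. Let $F_n$ and $F$ be the spectral distribution functions of $S(W_1,\dots,W_D)$ and $S(s)$. Then, with probability at least $1-n^{-Q}$,*
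$$\sup_{x\in\mathbb R}|F_n(x)-F(x)|\le\frac{C\log^2n}{n},\qquad C=C(D,g,\mu_4,\kappa,Q).$$

**Corollary 2.5.** *Under the assumptions of Theorem 2.3, w.h.p.*
$$n\mu_P\big(B(z,(1-t)r)\big)-\frac{C\log^3n}{t}\le N_{B(z,r)}\le n\mu_P\big(B(z,(1+t)r)\big)+\frac{C\log^3n}{t}$$
*for all $|z|,r\le R$ and $0<t\le1/2$ with $tr\ge n^{-Q}$. If $T$ is fixed, then $\mu_n\to\mu_P$ weakly almost surely.*

*Proof.* Apply (2.1), with $2Q$ and $3R$, to radial majorants and minorants of the indicator with $\|\Delta f\|_{L^1}\le C/t$ and $\|\Delta f\|_{L^\infty}\le C(tr)^{-2}$. The last claim follows from (2.1) and the Borel–Cantelli lemma. ∎

**Corollary 2.6** (Elliptic matrices and their products). *Let*
$$X^{(q)}=\sqrt{(1+\rho_q)/2}\;S^{(q)}+\sqrt{(1-\rho_q)/2}\;A^{(q)},\qquad 1-\rho_q^2\ge n^{-\kappa},$$
*with $S^{(q)}$ real symmetric and $A^{(q)}$ real antisymmetric. Suppose the pairs $\sqrt n(S^{(q)}_{jk},A^{(q)}_{jk})$, $j<k$, and the variables $\sqrt nS^{(q)}_{jj}$ are independent and centred, with uniformly bounded densities and fourth moments. Suppose the pairs have identity covariance. Then (2.1) holds for $\mathbf X=X^{(1)}\cdots X^{(m)}$. For $m\ge2$ one has $\mu_P=\mu^{(m)}$. For $m=1$, $\mu_P$ is uniform on the ellipse with semi-axes $1\pm\rho_1$.*

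*Proof.* Conditions **(C1)** hold with the Hermitian matrices $S^{(q)}$, $-iA^{(q)}$ and a larger $\kappa$. For $m=1$ the Brown measure is computed in [BL01]. For $m\ge2$ and fixed $\rho_q\in(-1,1)$, the spectral distribution of the Gaussian product converges to $\mu^{(m)}$ by [ORSV15]. Corollary 2.5 therefore identifies $\mu_P$ with $\mu^{(m)}$. ∎

**Remark.** Both theorems are optimal up to the logarithmic factors, since a single eigenvalue contributes an error of order one. The exponent four cannot be lowered in Theorem 2.4: for tail index in $(2,4)$, linear statistics of Wigner matrices already fluctuate by a power of $n$ [BM16]. Theorem 2.3 does not cover discrete entries, unless they are smoothed by noise of size $n^{-C}$. It also excludes polynomials that involve both a real matrix and its transpose. Theorem 2.4 covers both situations.

Let us compare with [GNT17] for products of i.i.d. matrices. That paper needs no density. It assumes $4+\delta$ moments, stays away from the unit circle, and reaches probability $1-n^{-Q}$ only for truncated entries. Theorem 2.3 needs a density, but has none of these three restrictions. It also includes the origin, where the eigenvalue spacing is $n^{-m/2}$. Theorem 2.4 may overlap with [B26] in the bulk; it holds as well at all edges and singular points.

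## 3. Proof of Theorem 2.3

### 3.1. Linearization

Every polynomial can be written as $P=-\mathbf u^*V^{-1}\mathbf v$. Here $\mathbf u,\mathbf v$ are constant vectors, and $I-V$ is strictly upper triangular with linear forms as entries. For a monomial $cx_{q_1}\cdots x_{q_l}$, put $x_{q_1},\dots,x_{q_l}$ on the superdiagonal of $I-V$ and take $\mathbf u=e_1$, $\mathbf v=-ce_{l+1}$. In general take direct sums. The matrix
$$\mathbf A(z)=\begin{pmatrix}-z&\mathbf u^*\\ \mathbf v&V\end{pmatrix}\tag{3.1}$$
has Schur complement $P-z$. When it is evaluated at the $X^{(q)}$, we have $\det\mathbf A(z)=\det(\mathbf X-z)$, and $(\mathbf X-z)^{-1}$ is a corner of $\mathbf A(z)^{-1}$.

For a self-adjoint $S$ we write $S/2=-\mathbf u^*V^{-1}\mathbf v$ and use
$$L=\begin{pmatrix}-x&\mathbf u^*&\mathbf v^*\\ \mathbf u&0&V^*\\ \mathbf v&V&0\end{pmatrix}
=\mathbf C^*\left[(S-x)\oplus\begin{pmatrix}0&V^*\\V&0\end{pmatrix}\right]\mathbf C.\tag{3.2}$$
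Both $\mathbf C$ and $\mathbf C^{-1}$ have polynomial entries. The second summand is invertible and has symmetric spectrum.

### 3.2. The logarithmic potential

The following bound is proved in Section 6.

**Proposition 3.1.** *Assume **(C1)**. There is an integer $J=J(P)$ with the following property. For all $Q,R$ there are $C$ and a deterministic set $\mathcal E$ of area at most $n^{-Q}$ such that, for $|z|\le R$, $z\notin\mathcal E$ and $1\le k\le n/(2J)$,*
$$\mathbb P\Big(|\det(\mathbf X-z)|\ge n^{-Ck}\,\mathcal D_k(\mathbf X'-z)\Big)\ge1-n^{-Q}.$$
*Here $\mathbf X'$ is $P$ evaluated at the upper left corners of size $n'=n-Jk$.*

Fix $|z|\le R$. Let $g$ be the degree of $P$. Since $TT^*\ge n^{-\kappa}$, the polynomial $P(Ts)$ has a coefficient of modulus at least $n^{-C}$ at a word of length $g$. By Lemma A.1,
$$\tau\big(\mathbb 1_{[0,y]}(|p-z|)\big)\le n^Cy^{1/g},\qquad y>0.$$
Hence for $\varepsilon=n^{-C}$, with $C$ large,
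$$\tau\big(\mathbb 1_{[0,n\varepsilon]}(|p-z|)\big)\le\frac1n,\qquad 0\le\tfrac12\tau\log(|p-z|^2+\varepsilon^2)-\mathcal U(z)\le\frac1n.\tag{3.3}$$
The same holds with $T$ replaced by $\sqrt{n'/n}\,T$.

Put $\Psi(B)=\frac12\log\det(B^*B+\varepsilon^2)$. Theorem 2.4 applies to the polynomial $(P(Ts)-z)^*(P(Ts)-z)$. Integrating by parts over $[0,n^C]$ and using (3.3), we get w.h.p.
$$|\Psi(\mathbf X-z)-n\,\mathcal U(z)|\le C\log^3n.\tag{3.4}$$
Since $\log|\det(\mathbf X-z)|\le\Psi(\mathbf X-z)$, this is the required upper bound.

For the lower bound take $k=\lceil C_1\log^2n\rceil$. The corners of the $W_\alpha$, multiplied by $\sqrt{n/n'}$, satisfy **(C0)** in dimension $n'$. If $C_1$ is large, Theorem 2.4 and (3.3) show that w.h.p. $\mathbf X'-z$ has at most $k$ singular values in $[0,n\varepsilon]$. Therefore
$$\log\mathcal D_k(\mathbf X'-z)\ge\Psi(\mathbf X'-z)-Ck\log n.$$
The matrices $\mathbf X-z$ and $(\mathbf X'-z)\oplus I$ differ by a matrix of rank at most $Ck$, and their norms are at most $n^C$. By interlacing,
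$$|\Psi(\mathbf X-z)-\Psi(\mathbf X'-z)|\le Ck\log n.$$
Together with Proposition 3.1 and (3.4), this gives, for each $z\notin\mathcal E$, w.h.p.
$$\big|\log|\det(\mathbf X-z)|-n\,\mathcal U(z)\big|\le C\log^3n.\tag{3.5}$$

Let $\mathcal B$ be the random set of points $|z|\le R$ where (3.5) fails. By Fubini's theorem and Markov's inequality, its area is w.h.p. at most $n^{-2Q-4}$. When $\|\mathbf X\|\le n^C$, the left side of (3.5) has $L^2$-norm at most $Cn\log n$ on the disc. So its integral over $\mathcal B$ is at most $n^{-Q}$. Now (2.1) follows from Green's formula
$$\sum_jf(\lambda_j)-n\int f\,d\mu_P=\frac1{2\pi}\int\Delta f(z)\big[\log|\det(\mathbf X-z)|-n\,\mathcal U(z)\big]\,d^2z.\qquad∎$$

## 4. Local law for linear pencils

Let $K_1,\dots,K_D$ be Hermitian $d\times d$ matrices. Put
$$H=\sum_\alpha K_\alpha\otimes W_\alpha,\qquad\mathcal S[a]=\sum_\alpha K_\alpha aK_\alpha.$$
For $b\in M_d(\mathbb C)$ with $\operatorname{Im}b>0$, let $M(b)=(\mathrm{id}\otimes\tau)\big(\sum_\alpha K_\alpha\otimes s_\alpha-b\big)^{-1}$. It is known [HT05] that $\operatorname{Im}M>0$ and
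$$-M^{-1}=b+\mathcal S[M].\tag{4.1}$$

**Theorem 4.1.** *Assume **(C0)**. For every $Q$ there is $C_0=C_0(d,D,\mu_4,Q)$ such that the following holds with $\ell=C_0\log n$. If $\beta=\operatorname{Im}b>0$ and*
$$\beta^{1/2}\big(\operatorname{Im}M(b)\big)\beta^{1/2}\ge\frac{\ell^2}{n}I,\tag{4.2}$$
*then with probability at least $1-n^{-Q}$,*
$$\big\|\beta^{1/2}\big(\langle(H-b)^{-1}\rangle-nM(b)\big)\beta^{1/2}\big\|_1\le\ell.$$

The constant does not depend on the $K_\alpha$ or on $b$. The proof is given in Section 5.

### 4.1. Choice of the spectral parameter

Let $S$ be as in Theorem 2.4, and let $x$ lie in the convex hull of the spectrum of $S(s)$. Write $L=K_0+H$ for the pencil (3.2) evaluated at the $W_\alpha$, and $\mathsf L$ for the same pencil evaluated at $s$. By (3.2) and Lemma A.1,
$$\|\mathsf L\|\le C,\qquad(\operatorname{tr}\otimes\tau)\,\mathbb 1_{[0,y]}(|\mathsf L|)\le n^Cy^{1/g},\quad y>0.\tag{4.3}$$
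For $\beta>0$ put $\mathsf L_\beta=\beta^{-1/2}\mathsf L\beta^{-1/2}$ and $L_\beta=\beta^{-1/2}L\beta^{-1/2}$.

**Lemma 4.2.** *For every $\gamma\in[1/n,1/2]$ there is $\beta\ge n^{-C}I$ such that*
$$\gamma I\le(\mathrm{id}\otimes\tau)(1+\mathsf L_\beta^2)^{-1}\le C\gamma I,$$
*with $C$ independent of $\gamma$.*

*Proof.* Let
$$\mathcal F(\beta)=(\operatorname{tr}\otimes\tau)\log|\mathsf L-i\beta|,\qquad\mathcal V(\beta)=\mathcal F(\beta)-\gamma\log\det\beta.$$
The gradient of $\mathcal F$ is $Y=\operatorname{Im}M(-K_0+i\beta)>0$, so $\mathcal F$ is increasing. Moreover $\beta^{1/2}Y\beta^{1/2}=(\mathrm{id}\otimes\tau)(1+\mathsf L_\beta^2)^{-1}$. By multiplicativity of the Fuglede–Kadison determinant,
$$\mathcal F(\beta)=\log\det\beta+\tfrac12(\operatorname{tr}\otimes\tau)\log(1+\mathsf L_\beta^2)\ge\log\det\beta.$$
Hence for $0<\epsilon\le1$ the minimum $\psi(\epsilon)=\min_{\beta\ge\epsilon I}\mathcal V(\beta)$ is attained. Comparison with $\beta=I$ shows that a minimizer satisfies $\log\det\beta\le C$. All positive semidefinite directions are admissible at a minimizer, so $Y\ge\gamma\beta^{-1}$. This is the lower bound, for any $\epsilon$.

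By (4.3) we can choose $\epsilon_0=n^{-C}$ with $\mathcal F(\epsilon_0I)-\mathcal F(\epsilon_0^2I)\le1/n$. We have
$$\psi(\epsilon_0)\le\mathcal F(\epsilon_0I)+\gamma d\log(1/\epsilon_0),\qquad\psi(\epsilon_0^2)\ge\mathcal F(\epsilon_0^2I)-C\gamma.$$
Thus the non-decreasing function $\psi$ increases by at most $C\gamma\log(1/\epsilon_0)$ on $[\epsilon_0^2,\epsilon_0]$. It therefore has a point of differentiability $\epsilon$ in this interval with $\epsilon\psi'(\epsilon)\le C\gamma$.

Let $\beta$ be a minimizer for this $\epsilon$. Then $\psi(t\epsilon)\le\mathcal V(t\beta)$ for $t$ near $1$, with equality at $t=1$. Differentiating gives $\operatorname{tr}(\beta Y)-\gamma d=\epsilon\psi'(\epsilon)\le C\gamma$. This is the upper bound. ∎

### 4.2. Proof of Theorem 2.4

Take $\beta$ from Lemma 4.2 with $\gamma=\ell^2/n$. Put $\operatorname{sgn}y=1$ for $y>0$ and $\operatorname{sgn}y=-1$ for $y\le0$. Sylvester's law of inertia holds in every finite von Neumann algebra, so (3.2) gives
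$$\operatorname{Tr}\operatorname{sgn}L_\beta=n(1-2F_n(x)),\qquad(\operatorname{tr}\otimes\tau)\operatorname{sgn}\mathsf L_\beta=1-2F(x).\tag{4.4}$$

For $t\ge1$ let $b=-K_0+it\beta$. The left side of (4.2) then equals $(\mathrm{id}\otimes\tau)\,t^2(t^2+\mathsf L_\beta^2)^{-1}$. This increases with $t$, so (4.2) holds. W.h.p. $\|L_\beta\|+\|\mathsf L_\beta\|\le t_0/n$ for some $t_0=n^C$ that does not depend on $\ell$. Apply Theorem 4.1 on a polynomially fine grid in $[1,t_0]$ and use Lipschitz continuity in $t$. W.h.p.
$$\big|\operatorname{Tr}(L_\beta-it)^{-1}-n(\operatorname{tr}\otimes\tau)(\mathsf L_\beta-it)^{-1}\big|\le\frac{2\ell}{t},\qquad1\le t\le t_0.\tag{4.5}$$

Consider the function
$$\chi(y)=\frac2\pi\Big[\arctan y+\frac y{1+y^2}\Big]=\frac2\pi\operatorname{Re}\Big[\int_1^\infty\frac{dt}{y-it}+\frac1{y-i}\Big],$$
where the real part is taken under the integral. By (4.5),
$$|\operatorname{Tr}\chi(L_\beta)-n(\operatorname{tr}\otimes\tau)\chi(\mathsf L_\beta)|\le C\ell\log n,$$
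since the range $t>t_0$ contributes $O(1)$. Next, $|\operatorname{sgn}y-\chi(y)|\le C(1+y^2)^{-1}$. By Lemma 4.2 and (4.5) at $t=1$,
$$n(\operatorname{tr}\otimes\tau)(1+\mathsf L_\beta^2)^{-1}+\operatorname{Tr}(1+L_\beta^2)^{-1}\le C\ell^2.$$
With (4.4) this gives $n|F_n(x)-F(x)|\le C\log^2n$ w.h.p.

By Lemma A.1, $F$ is continuous. A union bound over points $x_i$ with $F(x_i)=i/n$, $1\le i<n$, and monotonicity complete the proof. ∎

## 5. Proof of Theorem 4.1

The statement is invariant under conjugation of $b$ and the $K_\alpha$ by $\beta^{-1/2}$. So we assume $\beta=I$. In this section constants depend only on $d,D,\mu_4$, and not on $\ell$.

### 5.1. Matrix inequalities

For $A,B\ge0$ write $x\lhd(A,B)$ if $\begin{pmatrix}A&x\\x^*&B\end{pmatrix}\ge0$. Write $x\lhd A$ if $x\lhd(A,A)$. For $A,B>0$ the relation means $\|A^{-1/2}xB^{-1/2}\|\le1$.

This relation is additive and monotone in $(A,B)$. It is preserved by the completely positive maps $\mathcal S$ and $\langle\cdot\rangle$. It implies $cxc'\lhd(cAc^*,c'^*Bc')$ and
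$$\|y^{1/2}xy'^{1/2}\|_2^2\le\operatorname{tr}(yA)\operatorname{tr}(y'B),\qquad y,y'\ge0.\tag{5.1}$$
We also use that $\|A^{1/2}xA^{1/2}\|_1=\max_{a\lhd A}|\operatorname{tr}(ax)|$, that $w^{-1}\lhd(\operatorname{Im}w)^{-1}$ when $\operatorname{Im}w>0$, and that $\operatorname{tr}(x\mathcal S[y])=\operatorname{tr}(\mathcal S[x]y)$.

Put
$$M=M(b),\quad Y=\operatorname{Im}M,\quad\omega=-M^{-1},\quad\Omega=\operatorname{Im}\omega,\quad\gamma=\ell^2/n.$$
By (4.1), $\Omega=I+\mathcal S[Y]$. Also $Y=M\Omega M^*=M^*\Omega M$ and $Y^{-1}=\Omega+(\operatorname{Re}\omega)\Omega^{-1}(\operatorname{Re}\omega)$. Together with (4.2) this gives
$$\mathcal S[Y]\le\Omega\le Y^{-1}\le\gamma^{-1}I,\qquad M\lhd(Y,\Omega^{-1}),\qquad M\lhd(\Omega^{-1},Y).\tag{5.2}$$

### 5.2. The characteristic

For $0\le j\le n$ define
$$b_j=\omega-\frac jn\mathcal S[M],\qquad\beta_j=\operatorname{Im}b_j=I+\Big(1-\frac jn\Big)\mathcal S[Y],\qquad\theta_j=\frac1n\operatorname{tr}\big(\beta_{j+1}^{-1}\mathcal S[Y]\big),$$
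the last for $j<n$. Then $b_n=b$ and $\beta_0=\Omega$, and the $\beta_j$ commute and decrease. By (5.2), $\theta_j\le d/\ell^2$ and $\beta_j^{-1}\le I\le Y/\gamma$. Consequently
$$\mathcal S[Y]\le n\theta_j\beta_{j+1},\qquad\operatorname{tr}(\Omega^{-1}\mathcal S[Y])\le\min(d,n\theta_j),\qquad\operatorname{tr}(\Omega^{-1}\mathcal S[\beta_{j+1}^{-1}])\le\frac d\gamma.\tag{5.3}$$
Since $\log\det\beta_j-\log\det\beta_{j+1}\ge\theta_j/2$,
$$\sum_j\theta_j\le2\log\det\Omega\le2d\log n.\tag{5.4}$$

Let $H_j$ be formed from the upper left $j\times j$ corners of the $W_\alpha$. Let $\mathbb E_j$ denote conditional expectation given these corners. Put
$$\Lambda_j=\langle(H_j-b_j)^{-1}\rangle-jM,\qquad x_j=\beta_j^{1/2}\Lambda_j\beta_j^{1/2},\qquad x_0=0.$$
We must show that $\|x_n\|_1\le\ell$ with the stated probability.

**Lemma 5.1.** *On the event $\|x_j\|_1\le\ell$ there is a linear map $\mathcal T$ on $(M_d(\mathbb C),\|\cdot\|_1)$, determined by the $j\times j$ corners, such that*
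$$\|\mathcal T\|\le1+\frac{2\theta_j}{\ell},\qquad\|\mathcal T-\mathrm{id}\|\le C\theta_j,\qquad\|\mathbb E_jx_{j+1}-\mathcal Tx_j\|_1\le C\theta_j.$$
*Moreover, $\xi=x_{j+1}-\mathbb E_jx_{j+1}$ satisfies $\|\xi\|_1\le2d$ and $\mathbb E_j\|\xi\|_1^2\le C\theta_j$.*

*Proof.* Write $\theta=\theta_j$, $b'=b_{j+1}$, $\beta'=\beta_{j+1}$, and
$$G=(H_j-b_j)^{-1},\qquad G'=(H_j-b')^{-1},\qquad\Xi=b_j-b'=\mathcal S[M]/n.$$
Recall that $\operatorname{Im}G'=G'\beta'G'^*=G'^*\beta'G'$, and that $\beta'^{1/2}G\beta'^{1/2}$ and $\beta'^{1/2}G'\beta'^{1/2}$ have norm at most one. Throughout, $a$ is an arbitrary matrix with $a\lhd\beta'$.

*Step 1: moving the spectral parameter.* Apply $\mathcal S$ to the last two relations in (5.2), and use (5.1) and (5.3). This gives
$$\|\beta'^{-1/2}\Xi\beta'^{-1/2}\|_2^2\le\frac{d\theta}{\ell^2}\le1,\qquad\|Y^{1/2}\Xi\beta'^{-1/2}\|_2^2+\|\beta'^{-1/2}\Xi Y^{1/2}\|_2^2\le\frac{2d\theta}n.\tag{5.5}$$
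By hypothesis, $\langle\operatorname{Im}G\rangle\le jY+\ell\beta_j^{-1}\le2nY$. The identity $G'=G-G\Xi G'$ and the first bound in (5.5) give $\operatorname{Im}G'\le4\operatorname{Im}G$. Hence
$$\langle\operatorname{Im}G'\rangle\le8nY.\tag{5.6}$$

Next, $G-G'=G'\Xi G'+G'\Xi G\Xi G'$. By (5.5) and (5.6),
$$|\operatorname{Tr}(aG'\Xi G\Xi G')|\le\|\beta'^{1/2}G'\Xi\beta'^{-1/2}\|_2\,\|\beta'^{-1/2}\Xi G'\beta'^{1/2}\|_2\le C\theta.$$
Introduce
$$\Lambda'=\langle G'\rangle-(j+1)M,\qquad\bar Z_a=a+\tfrac1n\mathcal S[\langle G'aG'\rangle].$$
Since $\operatorname{Tr}(aG'\Xi G')=\operatorname{tr}(M(\bar Z_a-a))$, we obtain
$$\operatorname{tr}(a\Lambda')=\operatorname{tr}(a\Lambda_j)-\operatorname{tr}(M\bar Z_a)+O(\theta).\tag{5.7}$$

We have $G'aG'\lhd\operatorname{Im}G'$, so
$$\bar Z_a\lhd\beta'+\tfrac1n\mathcal S[\langle\operatorname{Im}G'\rangle]\le9\Omega.$$
As $M\lhd\Omega^{-1}$, it follows that $|\operatorname{tr}(M\bar Z_a)|\le9d$. Then (5.7) shows
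$$\|\beta'^{1/2}(\Lambda'-\Lambda_j)\beta'^{1/2}\|_1\le C,\qquad\Lambda'\lhd2\ell\beta'^{-1}.\tag{5.8}$$
This improves (5.6) to $\langle\operatorname{Im}G'\rangle\le(j+1+2n/\ell)Y$. Since $\beta'+\frac{j+1}n\mathcal S[Y]=\Omega$, we conclude that
$$\bar Z_a\lhd(1+2/\ell)\,\Omega.\tag{5.9}$$

*Step 2: adding a row and a column.* Write $H_{j+1}=\begin{pmatrix}H_j&r\\r^*&h\end{pmatrix}$, and put
$$Z=b'-h+r^*G'r,\qquad Z_a=a+r^*G'aG'r,\qquad\zeta=Z-\omega.$$
Schur's formula gives
$$\operatorname{tr}(a\Lambda_{j+1})=\operatorname{tr}(a\Lambda')-\operatorname{tr}(Z^{-1}Z_a).\tag{5.10}$$
Since $Z_a\lhd\beta'+r^*(\operatorname{Im}G')r=\operatorname{Im}Z$, we always have
$$|\operatorname{tr}(Z^{-1}Z_a)|\le d.\tag{5.11}$$
This proves $\|\xi\|_1\le2d$.

By **(C0)**, $\mathbb E_j\,r^*Br=\mathcal S[\langle B\rangle]/n$ for any $B$ determined by the corners. Thus $\mathbb E_jZ_a=\bar Z_a$ and $\mathbb E_j\zeta=\mathcal S[\Lambda']/n$. Put $Z_a^\circ=Z_a-\bar Z_a$, and measure fluctuations in the norm
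$$|y|_*=\|\Omega^{-1/2}yY^{1/2}\|_2.$$
We claim that
$$\mathbb E_j|\zeta|_*^2+\mathbb E_j|Z_a^\circ|_*^2\le C\theta.\tag{5.12}$$

First, by (5.8), (5.1) and (5.3),
$$|\mathbb E_j\zeta|_*^2\le\frac{4\ell^2}{n^2}\operatorname{tr}(\Omega^{-1}\mathcal S[\beta'^{-1}])\operatorname{tr}(Y\mathcal S[\beta'^{-1}])\le4d\theta.$$
Second, $\mathbb E_j|h|_*^2\le Cn^{-1}\operatorname{tr}(\Omega^{-1}\mathcal S[Y])\le C\theta$.

Third, a quadratic form in independent centred vectors with bounded fourth moments has variance at most $C$ times the sum of the squared moduli of its coefficients. Applied entrywise, this yields
$$\mathbb E_j\big|r^*Br-\mathbb E_jr^*Br\big|_*^2\le\frac C{n^2}\operatorname{Tr}\big(\mathcal S[\Omega^{-1}]\,B\,\mathcal S[Y]\,B^*\big).$$
Both $B=G'$ and $B=G'aG'$ satisfy $B\beta'B^*\le\operatorname{Im}G'$. By (5.3) and (5.6), the right side is then at most $C\theta\operatorname{tr}(\mathcal S[\Omega^{-1}]Y)\le C\theta$. This proves (5.12).

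For a matrix $y$ let $\hat y=\Omega^{-1/2}yM\Omega^{1/2}$, so that $\|\hat y\|_2=|y|_*$. Since $-Z^{-1}=M(I-\zeta M)^{-1}$,
$$-\operatorname{tr}(Z^{-1}Z_a)=\operatorname{tr}\big((I-\hat\zeta)^{-1}\hat Z_a\big).$$
Also $|\bar Z_a|_*\le C$ by (5.9) and (5.2). Therefore
$$-\operatorname{tr}(Z^{-1}Z_a)=\operatorname{tr}(M\bar Z_a)+\operatorname{tr}(MZ_a^\circ)+\operatorname{tr}(\zeta M\bar Z_aM)+O\big(|\zeta|_*^2+|\zeta|_*|Z_a^\circ|_*\big).\tag{5.13}$$
If $|\zeta|_*\le1/2$, this is the Neumann expansion. Otherwise every term is bounded by the error term, the left side because of (5.11). The same two cases show that
$$|\operatorname{tr}(Z^{-1}Z_a)+\operatorname{tr}(M\bar Z_a)|\le C(|\zeta|_*+|Z_a^\circ|_*).$$
Letting $\beta'^{-1/2}a\beta'^{-1/2}$ run over the matrix units and using (5.12), we get $\mathbb E_j\|\xi\|_1^2\le C\theta$.

*Step 3: the contraction.* Put $a^\sharp=\mathcal S[M\bar Z_aM]/n$. It depends linearly on $a$. By (5.9) and $M\Omega M^*=M^*\Omega M=Y$,
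$$a^\sharp\lhd\Big(1+\frac2\ell\Big)\frac{\mathcal S[Y]}n\le2\theta\beta'.\tag{5.14}$$
Combine (5.7), (5.10), (5.12) and (5.13). The terms $\operatorname{tr}(M\bar Z_a)$ cancel, leaving
$$\mathbb E_j\operatorname{tr}(a\Lambda_{j+1})=\operatorname{tr}(a\Lambda_j)+\operatorname{tr}(a^\sharp\Lambda')+O(\theta)=\operatorname{tr}\big((a+a^\sharp)\Lambda_j\big)+O(\theta).$$
The last step uses (5.8) and (5.14). Since $\beta'+\mathcal S[Y]/n=\beta_j$, (5.14) and (5.3) give
$$a+a^\sharp\lhd(1+2\theta/\ell)\,\beta_j.$$

Define $\mathcal T$ by
$$\operatorname{tr}\big(a\beta'^{-1/2}(\mathcal Tx)\beta'^{-1/2}\big)=\operatorname{tr}\big((a+a^\sharp)\beta_j^{-1/2}x\beta_j^{-1/2}\big).$$
The bounds on $\|\mathcal T\|$ and on $\mathbb E_jx_{j+1}-\mathcal Tx_j$ follow by duality. The bound on $\mathcal T-\mathrm{id}$ follows from (5.14), because $\beta'$ and $\beta_j$ commute and $\beta'\le\beta_j\le(1+\theta)\beta'$. ∎

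### 5.3. Conclusion

Let $\Phi(x)=\int\|x+y\|_1\varrho(y)\,dy$, where $\varrho$ is a smooth probability density supported in $\|y\|_1\le1$. Then $|\Phi(x)-\|x\|_1|\le1$, the function $\Phi$ is $1$-Lipschitz, and its second derivatives are bounded.

Suppose $\|x_j\|_1\le\ell$. Writing $\mathcal Tx_j+y=\mathcal T(x_j+y)+(\mathrm{id}-\mathcal T)y$, we find
$$\Phi(\mathcal Tx_j)\le(1+2\theta_j/\ell)\Phi(x_j)+C\theta_j\le\Phi(x_j)+C\theta_j.$$
By Taylor's formula and Lemma 5.1, $\mathbb E_j\Phi(x_{j+1})\le\Phi(x_j)+C\theta_j$. The difference $\Phi(x_{j+1})-\mathbb E_j\Phi(x_{j+1})$ is bounded by $4d$, and its conditional variance is at most $C\theta_j$.

Stop the process the first time $\|x_j\|_1>\ell$. By (5.4), the total drift and the total conditional variance up to that time are at most $C\log n$. Freedman's inequality [F75] bounds the probability that the stopped process $\Phi(x_j)$ ever exceeds $C\log n+u$ by $\exp(-cu^2/(\log n+u))$. Take $u=\ell/2$ and $C_0$ large. Then the process is stopped with probability at most $n^{-Q}$. ∎

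## 6. Estimation of the determinant

Let $d$ now be the size of the pencil (3.1), and let $\mathbf A_0(z)$ be its value when all variables are zero. Then $\det\mathbf A_0(z)=P(0)-z$. For $z\ne P(0)$ write
$$\mathbf A(z)=\mathbf A_0(z)\,\mathbf B,\qquad\mathbf B=I+\sum_qc_q(z)\otimes X^{(q)},$$
where the $c_q$ are rational in $z$. Primes denote the same objects formed from the $n'\times n'$ corners.

### 6.1. Auxiliary lemmas

Call a tuple of $r\times r$ matrices *$\delta$-spanning* if every $r\times r$ matrix unit is a linear combination of words of length between $2$ and $2d^2$ in the tuple, with coefficients of modulus at most $1/\delta$.

**Lemma 6.1.** *For all $Q,R$ there are $C$ and a set $\mathcal E$ of area at most $n^{-Q}$ such that the following holds for $|z|\le R$, $z\notin\mathcal E$. We have $|z-P(0)|\ge n^{-C}$. In some orthonormal basis the $c_q(z)$ are block upper triangular, and each tuple of diagonal blocks is either zero or $n^{-C}$-spanning.*

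*Proof.* Fix $z\ne P(0)$ and take an orthonormal basis adapted to a composition series of $\mathbb C^d$ under the $c_q(z)$. By Burnside's theorem, a non-zero irreducible tuple of size $r$ generates $M_r(\mathbb C)$. The words of length between $1$ and $r^2$ then span $M_r(\mathbb C)$, and so do their pairwise products. Hence the triangular form exists with some $\delta>0$ in place of $n^{-C}$.

Let $\delta(z)\in(0,1]$ be the supremum of the admissible $\delta\le1$. By the Tarski–Seidenberg theorem this is a semialgebraic function of $(\operatorname{Re}z,\operatorname{Im}z)$. So it satisfies a non-trivial identity $\sum_iR_i(z)\delta(z)^i=0$, where the $R_i$ are real polynomials in these two variables [BCR98]. As $\delta(z)>0$, we may divide by a power of $\delta$ and assume $R_0\not\equiv0$. Then $\delta(z)\ge c|R_0(z)|$ for $|z|\le R$. The set where $|R_0(z)|\le t$ has area at most $Ct^c$ in this disc, and the lemma follows. ∎

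Call an entry $X^{(q)}_{jk}$ *new* if $\max(j,k)>n'$. The new entries with the same unordered pair $\{j,k\}$ form a *group*. The groups are independent of each other and of the corners. For a polynomial $\pi$, let $\|\pi\|$ be the largest modulus of its coefficients.

**Lemma 6.2.** *Let $\pi$ be a deterministic polynomial in the new entries. Suppose its total degree is at most $h$, where $1\le h\le Cn$, and its degree in each group is at most $2d$. Then w.h.p. $|\pi(X)|\ge n^{-Ch}\|\pi\|$, uniformly in $\pi$.*

*Proof.* First let $\pi$ depend on one group. The subspace in **(C1)** spans over $\mathbb C$. So the restriction of $\pi$ to it, in real coordinates, has a coefficient of modulus at least $c\|\pi\|$. In a ball of radius $n^{C}$, the set where $|\pi|\le t\|\pi\|$ has Lebesgue measure at most $n^{C'}t^{1/(2d)}$ [CW01]. By the density and moment assumptions, w.h.p. $|\pi(X)|\ge n^{-C}\|\pi\|$.

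In general, w.h.p. all entries are bounded by $n^{C_1}$. There are at most $mn^2$ variables. Put $\Theta=4mn^{C_1+2}$, and choose a monomial $\nu$ that maximizes $|\pi_\nu|\Theta^{\deg\nu}$, where $\pi_\nu$ is its coefficient. Then $|\pi_\nu|\ge\Theta^{-h}\|\pi\|$.

The monomial $\nu$ involves at most $h$ groups. Substitute the values of all the other groups. By maximality, the coefficient of $\nu$ changes by at most $|\pi_\nu|\sum_{l\ge1}4^{-l}\le|\pi_\nu|/2$. Now substitute the remaining groups one at a time. Each time, apply the one-group bound to a coefficient polynomial that contains the largest coefficient. This loses a factor $n^{-C}$ at most $h$ times. ∎

### 6.2. Proof of Proposition 3.1

Fix $z\notin\mathcal E$ and the basis of Lemma 6.1. Condition on the corners, whose norms we may assume to be at most $n^C$. Let $\mathbf B_1,\mathbf B_2,\dots$ be the diagonal blocks of $\mathbf B$. We claim that, for each $i$, w.h.p.
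$$|\det\mathbf B_i|\ge n^{-Ck}\max_{0\le l\le k}\mathcal D_l(\mathbf B_i').\tag{6.1}$$

This is trivial for a zero tuple. Otherwise $\mathbf B_i=I+\sum_qc_q\otimes X^{(q)}$ with an $n^{-C}$-spanning tuple $(c_q)$ of size $r\le d$. Regard $\det\mathbf B_i$ as a polynomial $\pi$ in the new entries. These lie in $rJk$ rows and $rJk$ columns, so $\deg\pi\le2dJk$. The degree in each group is at most $2d$. We bound $\|\pi\|$ from below by evaluating $\pi$ at suitable points.

Take a word $c_{q_1}\cdots c_{q_l}$ with $l\ge2$, indices $x,y\le n'$, and distinct indices $\nu_1,\dots,\nu_{l-1}>n'$. Set
$$X^{(q_1)}_{x\nu_1}=t,\qquad X^{(q_2)}_{\nu_1\nu_2}=\dots=X^{(q_l)}_{\nu_{l-1}y}=1,$$
and set all other new entries to zero. The block of $\mathbf B_i$ indexed by the new indices is unipotent. Its Schur complement is
$$\mathbf B_i'+(-1)^{l-1}t\,c_{q_1}\cdots c_{q_l}\otimes e_xe_y^*.$$
Paths through disjoint sets of new indices contribute additively.

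Let $J$ be $2d^2$ times the number of words of length at most $2d^2$. By the spanning property, $J$ new indices suffice to add to $\mathbf B_i'$ any matrix unit of $M_r\otimes M_{n'}$, multiplied by a scalar of modulus one. The entries used are bounded by $n^C$. So for any $l\le k$ matrix units $E_1,\dots,E_l$ and $|t_1|=\dots=|t_l|=1$,
$$\big|\det(\mathbf B_i'+t_1E_1+\dots+t_lE_l)\big|\le n^{Ck}\|\pi\|.$$
Up to sign, every minor of $\mathbf B'_i$ with $l$ rows and columns deleted is the coefficient of $t_1\cdots t_l$ in such a determinant. Hence every such minor is at most $n^{Ck}\|\pi\|$ in modulus, and $\mathcal D_l(\mathbf B_i')\le n^{Ck}\|\pi\|$. Lemma 6.2 now gives (6.1).

It remains to assemble the blocks. Use repeatedly the identity
$$\begin{pmatrix}A&B\\0&A_1\end{pmatrix}=\begin{pmatrix}I&0\\0&A_1\end{pmatrix}\begin{pmatrix}I&B\\0&I\end{pmatrix}\begin{pmatrix}A&0\\0&I\end{pmatrix}.$$
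It writes $\mathbf B'$ as a product of the matrices $I\oplus\mathbf B_i'\oplus I$ and at most $d$ unipotent matrices whose inverses have norm at most $n^C$. By submultiplicativity and (6.1),
$$\mathcal D_k(\mathbf B')\le n^{Ck}\prod_i\max_{l\le k}\mathcal D_l(\mathbf B_i')\le n^{Ck}|\det\mathbf B|.$$

The matrix $(\mathbf X'-z)^{-1}$ is a corner of $\mathbf A'(z)^{-1}$, and the two determinants agree. So $\mathcal D_k(\mathbf X'-z)\le\mathcal D_k(\mathbf A'(z))$; singular cases follow by continuity. Since $\|\mathbf A_0(z)^{-1}\|\le n^C$ and $|P(0)-z|\ge n^{-C}$,
$$\mathcal D_k(\mathbf X'-z)\le n^{Ck}|P(0)-z|^{n'}\mathcal D_k(\mathbf B')\le n^{Ck}|P(0)-z|^{n}|\det\mathbf B|=n^{Ck}|\det(\mathbf X-z)|.\qquad∎$$

## Appendix A. Small singular values of free polynomials

The following argument is a version of the degree reduction used in [CS16, BaM20]. We include it because we need an explicit dependence on the coefficients.

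**Lemma A.1.** *Let $S$ be a polynomial of degree $g\ge1$, not necessarily self-adjoint. Suppose some word of length $g$ has coefficient $c\ne0$. Then*
$$\tau\big(\mathbb 1_{[0,y]}(|S(s)|)\big)\le C_g(y/|c|)^{1/g},\qquad y>0.$$

*Proof.* Realize $s$ on the full Fock space, with vacuum vector $\mathbf 1$ and vacuum projection $\Pi$. The right annihilation operators $R_\alpha$ have norm one and satisfy $[R_\alpha,s_{\alpha'}]=\delta_{\alpha\alpha'}\Pi$.

Let $e$ and $e'$ be the spectral projections of $|S|$ and $|S^*|$ on $[0,y]$. They have the same trace $t$, which we may assume positive. Moreover $\|Se\|\le y$ and $\|e'S\|\le y$.

Let $\alpha$ be the first letter of the distinguished word, and let $c_w$ be the coefficient of the word $w$ in $S$. Then $\|e'[R_\alpha,S]e\|\le2y$, and
$$[R_\alpha,S]=\sum_{w=w_1s_\alpha w_2}c_w\,w_1\Pi w_2.$$
Pair on the left with the vector $e'\mathbf 1$, whose norm is $\sqrt t$. We obtain
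$$\tau(eS_1^*S_1e)\le\frac{4y^2}{t},\qquad S_1=\frac1t\sum_{w=w_1s_\alpha w_2}c_w\,\tau(e'w_1)\,w_2.$$
The polynomial $S_1$ has degree $g-1$, and again has coefficient $c$ at a word of that length.

Let $e_1$ be the spectral projection of $|S_1|$ on $[0,y_1]$, where $y_1=4y/t$. Then $y_1^2(t-\tau(e_1))\le4y^2/t$, so $\tau(e_1)\ge t/2$. After $g$ such steps we reach the constant polynomial $c$, with a non-zero spectral projection on $[0,C_gy/t^g]$. Hence $|c|\le C_gy/t^g$. ∎
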